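# Long common subsequences among logarithmically many words

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that there are absolute constants $C,\delta>0$ such that among any $C\log n$ binary words of length $n$, some two have a common subsequence longer than $(1/2+\delta)n$. The order $\log n$ is best possible. The previous bound, due to Guruswami, He and Li, was $\exp((\log n)^{O(1)})$. Thus the largest binary code correcting a fixed fraction of deletions slightly below $1/2$ has $\Theta(\log n)$ codewords. The analogous statement holds over every alphabet.

The proof applies a particle system resembling the frog dynamics of Bukh and Cox to a pair of arbitrary words. It shows that two balanced words without a long common subsequence must oscillate on very different scales.

## 1 Introduction

**The code size problem.** For words $U$ and $V$, let $\operatorname{LCS}(U,V)$ be the greatest length of a word that can be obtained from each of them by deleting letters. A set of $n$-letter words corrects $d$ adversarial deletions exactly when $\operatorname{LCS}<n-d$ for every pair of its members.

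Among any $q+1$ words over a $q$-letter alphabet, two have the same most frequent letter, and hence have $\operatorname{LCS}\ge n/q$. We ask how many words are needed to force slightly more. Let $N_q(n,\delta)$ be the largest number of $n$-letter words over $q$ letters in which every pair has $\operatorname{LCS}\le(1/q+\delta)n$. For the binary alphabet, the following is known.

1. Periodic words with widely separated periods give $N_2(n,\delta)=\Omega(\log n)$ for every fixed $\delta>0$ [3, 4]. Bukh and Ma [3] proved that any $r+4$ sufficiently long words include two with $\operatorname{LCS}\ge n/2+\Omega(r^{-9})n^{1-1/r}$. This gives no upper bound when $\delta$ is fixed.
2. Bukh, Guruswami and Håstad [2] showed that $N_2(n,\delta)$ is exponential in $n$ once $\delta>3/2-\sqrt2$.
3. Guruswami, He and Li [5], answering a question from [6], proved that $N_2(n,\delta)\le\exp((\log n)^{A})$ for some absolute constants $A,\delta>0$.

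For small fixed $\delta$, this leaves $N_2(n,\delta)$ anywhere between $\log n$ and $\exp((\log n)^A)$. We close the gap.

**Theorem 1.** *Fix $q\ge2$.*

1. *If $0<\delta<1/2$, then $N_q(n,\delta)\ge \log n/\log\lceil2/\delta\rceil$.*
2. *For every $R>1$ there are $\delta>0$ and $C$ such that $N_q(n,\delta)\le\log_Rn+C$ for all $n$.*

*In particular, $N_q(n,\delta)=\Theta(\log n)$ for every sufficiently small fixed $\delta>0$, and $N_q(n,\delta)=o(\log n)$ if $\delta\to0$.*

Part 1 is the known construction. Part 2 is new.

**Scales.** From now on words are binary unless stated otherwise. A *subword* consists of consecutive letters. We write $|U|$ for the length of $U$, $\|U\|$ for its number of ones, and $U_{<x}=U_0\cdots U_{x-1}$ for its prefixes. The *bias* of $U$ is its number of ones minus its number of zeros. The *oscillation* $\operatorname{osc}U$ is the maximum of $|\operatorname{bias}X|$ over subwords $X$ of $U$.

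Theorem 1 comes from an inverse theorem, which says that the mechanism behind the known construction is unavoidable.

**Theorem 2.** *For every $R>1$ there are $\delta>0$ and $t$ such that the following holds for large $n$. One can assign to each word $u$ of length $n$ with $\operatorname{osc}u\le\delta n$ an integer $m(u)\in[1,tn]$ so that, for any two such words,*
$$\operatorname{LCS}(u,v)\le(1/2+\delta)n\quad\Longrightarrow\quad\max\Bigl\{\frac{m(u)}{m(v)},\frac{m(v)}{m(u)}\Bigr\}\ge R .$$

The number $m(u)$ is the scale at which one fixed central block of $u$ oscillates. The difficulty is that the scale of a word may vary with position. In [5] this is handled by recording statistics in polylogarithmically many intervals, which is the source of the bound there. We have to show that a single number is enough.

**Frogs.** Bukh and Cox [1] studied the LCS of a periodic word with a random one. They write the period on a ring of lily pads, and let each letter of the other word poke the frogs that sit on matching pads. Their key observation for exact computations is that the total speed of a group of frogs can be found by forgetting which frog is which.

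We use the same ring and terminology, and our counting is also unlabelled, but there are two differences. In [1] the frogs encode the optimal alignments, whereas each of our frogs traces out one common subsequence. Also, we have no randomness, and so no stationary distribution. Instead we confine the frogs to $w+1$ explicit arrangements, selected by a carrier of capacity $w$ as in the box–ball system [7].

For an integer $w\ge1$, let the *defect* $\sigma_w(U)$ be the least number of letters whose deletion brings the oscillation of $U$ down to at most $w$. Throughout, the constants in $O(\cdot)$ are absolute. Counting frogs gives the following inequality.

**Theorem 3.** *Let $0<\eta\le1/2$, and let $X$ and $Y$ each have exactly $r\ge1$ ones and oscillation at most $\eta r$. Suppose that $\mu,\lambda\ge0$, that $\mu+\lambda=1$, and that*
$$\operatorname{LCS}(X',Y')\le\mu\|X'\|+\lambda\|Y'\|+\eta r$$
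*for all subwords $X'$ of $X$ and $Y'$ of $Y$. Then for every $w\le\eta r$, the numbers $z=\sigma_w(X)/|X|$ and $z'=\sigma_w(Y)/|Y|$ satisfy*
$$\mu z+\lambda z'\le zz'+O(\eta).$$

Several further ideas are borrowed. From [5] we take the strategy of matching ones by default and switching to zeros on zero-rich subwords, the pigeonholing of coarse densities, and the reduction from $q$ letters to two. Comparing a common subsequence with the unequal lengths that it uses in the two words follows the notion of span in [2].

Section 2 collects the properties of the defect. Section 3 introduces the frogs and proves Theorem 3. Section 4 shows that two balanced words always have prefixes on which one can do better than matching ones. We prove Theorems 1 and 2 in Section 5, and Section 6 contains remarks.

## 2 Defects

### 2.1 Basic definitions and properties

We picture a word as a walk, with a step up for each $1$ and a step down for each $0$. The oscillation is then the width of the range of the walk. A word is *$t$-thick* if each of its runs, except possibly the first and the last, has length at least $t$. Subwords of a $t$-thick word are $t$-thick. We drop the subscript $w$ when it is fixed.

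**Lemma 4.** *Let $X$ and $Y$ be words.*

1. *We have $\sigma(X)+\sigma(Y)\le\sigma(XY)$. Appending a letter raises $\sigma$ by $0$ or $1$.*
2. *We have $\operatorname{osc}X\le\sigma(X)+w$.*
3. *If $w\le w'$, then $|X|-\sigma_w(X)\ge\frac w{w'}\bigl(|X|-\sigma_{w'}(X)\bigr)$.*
4. *If $X$ is $t$-thick, then $|X|-\sigma(X)\le w(|X|/t+2)$.*

*Proof.* A set of deletions that works for $XY$ works for each of $X$ and $Y$, and an appended letter can always be deleted. This gives part 1. Part 2 holds because one deletion lowers the oscillation by at most $1$.

For part 3, take a longest subsequence whose walk stays in an interval of length $w'$. Keep only the steps across the $w$ most used of its $w'$ unit subintervals. The resulting walk has oscillation at most $w$.

For part 4, a subsequence of oscillation at most $w$ has at most $w$ letters in each run. ∎

Define
$$\tau(X)=\frac{|X|+\sigma(X)}2,\qquad Z(X)=\tau(X)-\|X\|=\frac{\sigma(X)-\operatorname{bias}X}2 .$$
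Appending a letter raises $\tau$ by $1/2$ or $1$. By Lemma 4, we have $Z(X)\ge-w/2$ and $Z(XY)\ge Z(X)+Z(Y)$.

The *scale* $\operatorname{sc}X$ is the least $w\ge1$ for which $\sigma_w(X)\le|X|/2$.

**Lemma 5.** *If $X$ is $8$-thick and $|X|>16$, then $w=\operatorname{sc}X$ satisfies $w\le\operatorname{osc}X$ and $|X|/4\le\sigma_w(X)\le|X|/2$.*

*Proof.* The first bound holds because the defect vanishes when $w=\operatorname{osc}X$. Part 4 of Lemma 4 shows that $w\ge3$. Part 3 then gives $|X|-\sigma_w(X)\le\frac32(|X|-\sigma_{w-1}(X))\le\frac34|X|$. ∎

### 2.2 Carriers

A *forward carrier* along $U$ is a sequence of loads $\alpha_x\in\{0,\dots,w\}$ obeying the following rule. If $U_x=1$ then $\alpha_{x+1}=\alpha_x+1$, and if $U_x=0$ then $\alpha_{x+1}=\alpha_x-1$, unless this would leave $\{0,\dots,w\}$. In that case $\alpha_{x+1}=\alpha_x$, and we say that the letter *stalls*. So ones stall at load $w$ and zeros stall at load $0$.

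A *backward carrier* along $V$ is a sequence $\beta_y$ such that $w-\beta$, read from right to left, is a forward carrier along the reversal of $V$. Read from left to right, $\beta$ again rises at each non-stalled $1$ and falls at each non-stalled $0$. However, now *ones stall at load $0$ and zeros stall at load $w$*.

**Lemma 6.** *For a carrier of either kind and any subword $X$, the number of stalled letters in $X$ lies between $\sigma(X)$ and $\sigma(X)+w$. The number of stalled zeros in $X$ is within $w$ of $Z(X)$.*

*Proof.* The defect is unchanged by reversal, so we may take a forward carrier $\alpha$. The non-stalled letters form a walk in $[0,w]$, which gives the lower bound.

For the upper bound, delete $\sigma(X)$ letters so that the remaining ones drive a walk $\gamma$ in $[0,w]$. As we read $X$, the quantity
$$(\text{stalls so far})-(\text{deletions so far})+|\alpha-\gamma|$$
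never increases. Indeed, if a letter stalls but is not deleted, then $\gamma$ moves towards $\alpha$. If it is deleted but does not stall, then $|\alpha-\gamma|$ grows by at most $1$. In the other two cases nothing changes. The quantity starts at no more than $w$, and the upper bound follows.

Finally, the number of stalled ones minus the number of stalled zeros is within $w$ of $\operatorname{bias}X$. This gives the second assertion. ∎

In particular, $\sigma(XY)\le\sigma(X)+\sigma(Y)+2w$. Hence $\sigma$, $\tau$ and $Z$ are all additive under concatenation of two words, up to an error of $O(w)$.

## 3 Frog dynamics

### 3.1 Preliminaries

Fix $w$, a word $U$ containing both letters, and a word $V$. We unroll the ring of lily pads, so that there is a pad for each $x\in\mathbb Z$, labelled $U_{x\bmod|U|}$. A stretch of consecutive pads will be treated as a word.

The load of a forward carrier after one period is a nondecreasing function of its initial load, and so this function has a fixed point. Hence there is a $|U|$-periodic forward carrier $\alpha$ along the pads. Fix one, and fix a backward carrier $\beta$ along $V$. For $0\le b\le w$, define the arrangement
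$$A_b=\{x:\text{pad }x\text{ is labelled }1,\ \alpha_x\ge b\}\cup\{x:\text{pad }x\text{ is labelled }0,\ \alpha_x\le b\}.$$
It is periodic. It is also nonempty, because of any two consecutive pads labelled $10$ at least one belongs to it.

Initially there is a frog on each pad of $A_{\beta_0}$. For $y=0,1,\dots$, step $y$ goes as follows.

1. Each frog whose pad is labelled $V_y$ is poked, and *eats* that letter.
2. If $V_y$ stalls, then all frogs hop. Otherwise only the poked frogs hop.
3. A hopping frog lands on the first pad of $A_{\beta_{y+1}}$ strictly to its right.

A frog that hops from $x$ to $x'$ *passes* the pads $x,\dots,x'-1$. The letters eaten by one frog form a common subsequence of $V$ and the stretch of pads that it passes.

**Example.** For $U=1100$ and $w=2$, the loads are $0,1,2,1$. Modulo $4$ we have $A_0=\{0,1\}$, $A_1=\{1,3\}$ and $A_2=\{2,3\}$. A non-stalled $1$ takes $A_0$ to $A_1$ by moving both frogs. It takes $A_1$ to $A_2$ by moving only the frog on pad $1$.

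**Lemma 7.** *The frogs keep their order, and after $y$ steps they occupy exactly $A_{\beta_y}$. The set of pads passed in step $y$ is*
$$\begin{cases}\mathbb Z&\text{if }V_y\text{ stalls},\\ \{x:\alpha_{x+1}>\beta_y\}&\text{if }V_y\text{ is a non-stalled }1,\\ \{x:\alpha_{x+1}<\beta_y\}&\text{if }V_y\text{ is a non-stalled }0.\end{cases}$$
*Each of these pads is passed only by the nearest frog on it or to its left, and each of them that is labelled $V_y$ holds a frog.*

*Proof.* If $V_y$ stalls, then each frog moves to the pad of the next one. Moreover, $A_0$ contains all the ones and $A_w$ contains all the zeros. This settles the stalled case.

Let $V_y$ be a non-stalled $1$, and put $b=\beta_y<w$ and $P=\{x:\alpha_{x+1}>b\}$. The ones in $A_b$ are exactly the ones in $P$. No zero in $P$ lies in $A_b$ or $A_{b+1}$. If $P=\mathbb Z$, then both arrangements consist of all the ones, and we are done.

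Otherwise, let $[x_1,x_2)$ be a maximal interval of $P$. Then $x_1$ is a one with load $b$, and $x_2$ is a zero with load $b+1$. The arrangement $A_{b+1}$ arises from $A_b$ by removing every such $x_1$ and adding every such $x_2$. So each frog in $[x_1,x_2)$ hops to the next one of this interval, except that the last frog hops to $x_2$. This proves the lemma in this case.

The case of a non-stalled $0$ follows by exchanging the letters and replacing each load $b$ by $w-b$. ∎

The *profit* of a frog is the number of letters it eats minus the number of ones it passes. The *territory* of a finite group of consecutive frogs is the stretch from the pad of its first frog up to, but excluding, the pad of the first frog after the group.

**Lemma 8.**

1. *At every time, a stretch $X$ holds $\tau(X)+O(w)$ frogs.*
2. *Each pad is passed $\tau(V_{<y})+O(w)$ times in the first $y$ steps.*
3. *Suppose a group has territory $X$ just before step $y$. Its total profit in this step is $0$ if $V_y=1$, and is $-\operatorname{bias}X$ if $V_y$ is a stalled $0$. If $V_y$ is a non-stalled $0$, then the profit is at least the number of stalled zeros in $X$, minus $w$.*

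*Proof. Part 1:* The function $\min(\alpha,b)$ rises at the ones outside $A_b$, falls at the non-stalled zeros in $A_b$, and is otherwise constant. So the numbers of these two kinds of pads in $X$ differ by at most $w$. All stalled zeros lie in $A_b$. Hence $|A_b\cap X|$ is within $w$ of $\|X\|$ plus the number of stalled zeros in $X$. Now apply Lemma 6.

*Part 2:* Fix a pad $x$. The function $\max(\beta,\alpha_{x+1})$ rises at the ones of $V$ at which $x$ is not passed. It falls at the non-stalled zeros at which $x$ is passed, and is otherwise constant. The pad is passed at every stalled zero. We conclude as in part 1.

*Part 3:* Let $P$ be the set of passed pads. By Lemma 7, the group passes exactly the pads of $P\cap X$, and eats exactly those among them that are labelled $V_y$. The first two assertions follow.

In the last case, the profit is the number of zeros minus the number of ones in $P\cap X$. The function $\min(\alpha,\beta_y-1)$ rises at every one in $P$, and falls only at non-stalled zeros in $P$. So in $P\cap X$ the ones outnumber the non-stalled zeros by at most $w$. All stalled zeros lie in $P$, which gives the bound. ∎

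### 3.2 A full ring of frogs

*Proof of Theorem 3.* Run the dynamics with $U=X$ and $V=Y$, and follow one period's worth of consecutive frogs. Their territory is always one full period. Up to errors of $O(\eta r)$, we have
$$|X|=2r,\qquad\tau(X)=r(1+z),\qquad Z(X)=rz,$$
and likewise for $Y$. To the same accuracy, Lemmas 6 and 8 show that there are $r(1+z)$ frogs, and that $Y$ has $r(1-z')$ non-stalled zeros.

Up to errors of $O(\eta r^2)$, Lemma 8 now shows that the frogs pass $r^2(1+z')$ ones in total and make a total profit of at least $r^2z(1-z')$. So they eat at least
$$r^2\bigl(1+z+z'-zz'-O(\eta)\bigr)$$
letters.

Split the meal of each frog into pieces, according to the copy of $X$ in which the letters are eaten. In each step at most one of our frogs enters a new copy, so there are at most $|X|+|Y|=O(r)$ pieces. Each piece is a common subsequence of a subword of $X$ and a subword of $Y$. Summing the hypothesis over the pieces shows that the frogs eat at most
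$$\mu r^2(1+z')+\lambda r^2(1+z)+O(\eta r^2)$$
letters. Comparing the two bounds and using $\mu+\lambda=1$ gives the result. ∎

**Corollary 9.** *There is an absolute constant $C_1>16$ with the following property. In Theorem 3, suppose also that $X$ and $Y$ are $8$-thick and that $\eta<1/C_1$.*

- *If $\operatorname{sc}X\le\operatorname{sc}Y$, then $\lambda\le C_1\eta$ and $\operatorname{sc}X\le C_1\eta\operatorname{sc}Y$.*
- *If $\operatorname{sc}Y\le\operatorname{sc}X$, then $\mu\le C_1\eta$ and $\operatorname{sc}Y\le C_1\eta\operatorname{sc}X$.*

*Proof.* Lemma 5 applies to both words, since $r\ge1/\eta>16$. By symmetry, assume that $\operatorname{sc}X\le\operatorname{sc}Y$.

Take $w=\operatorname{sc}Y$. Then $z,z'\le1/2$, and so $zz'\le(\mu z+\lambda z')/2$. Theorem 3 gives $\mu z+\lambda z'=O(\eta)$. As $z'\ge1/4$, we get $\lambda=O(\eta)$.

Next take $w=\operatorname{sc}X$. Now $z\ge1/4$ and $\mu=1-O(\eta)$, so Theorem 3 gives $1-z'=O(\eta)$. On the other hand, part 3 of Lemma 4 gives $1-z'\ge\operatorname{sc}X/(2\operatorname{sc}Y)$. ∎

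### 3.3 A band of frogs

Matching ones gives a common subsequence of length $\min(\|U\|,\|V\|)$. The next result shows that if the defect is spread thinly, then we can nearly reach $\tau(U)=\|U\|+Z(U)$ instead.

**Proposition 10.** *There are absolute constants $\theta_0>0$ and $C_0\ge5$ with the following property. Let $\theta\le\theta_0$, and let $B$ be an integer with $w\le\theta B$. Suppose that $|\tau(U)-\tau(V)|\le1$, that $w|V|\le B^2$, and that every subword of $U$ or $V$ of length at most $B$ has defect at most $3\theta B$. Then*
$$\operatorname{LCS}(U,V)\ge\tau(U)-C_0\theta\bigl(Z(U)+Z(V)\bigr)-C_0B.$$

*Proof.* By Lemmas 4 and 6, every subword of length at most $3B$ has defect and absolute bias $O(\theta B)$. We may assume that $\tau(U)>4B$, and then $U$ contains both letters.

Let $V'$ be the shortest prefix of $V$ with $\tau(V')\ge\tau(U)-2B$. Run the dynamics with $U$ and $V'$. Number the frogs from left to right, starting with the first frog on a nonnegative pad, and follow frogs $1,\dots,B$.

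Suppose that frog $f\le B+1$ is on pad $x$ after $y$ steps. The number of frogs on pads $0,\dots,x-1$ is then $f-1$ plus the number of times pad $-1$ has been passed. By Lemma 8, this forces $x<|U|$ and
$$\tau(U_{<x})=\tau(V_{<y})+f+O(w).\tag{1}$$
Thus our frogs stay within the first copy of $U$, and their territory always has length at most $3B$. Each of them starts within $O(B)$ pads of the beginning of $U$ and finishes within $O(B)$ pads of its end. So each passes $\|U\|-O(B)$ ones.

We next bound their total profit, using part 3 of Lemma 8. The steps at stalled zeros of $V'$ cost at most $O(\theta B)(Z(V)+2w)$ in all. The terms $-w$ from the other steps cost at most $w|V|\le B^2$.

For the positive terms, consider a stalled zero of $U$ at a pad $x$ with $2B\le\tau(U_{<x})\le\tau(U)-3B$. There are at least $Z(U)-O(B)$ such pads. By (1), the pad $x$ lies in the territory throughout a range of steps that corresponds to a subword $Y$ of $V'$ with $\tau(Y)=B-O(w)$. This subword has length $2B-O(\theta B)$, and its defect and absolute bias are $O(\theta B)$. Hence it contains $(1-O(\theta))B$ non-stalled zeros. The pad $x$ contributes $1$ to the profit at each of these steps.

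Adding these contributions and dividing by $B$, we find a frog with profit at least
$$Z(U)-O(\theta)\bigl(Z(U)+Z(V)\bigr)-O(B).$$
Its meal is the required common subsequence. ∎

## 4 Heights

Throughout this section, fix $0<\varepsilon<1/12$ and put
$$g(i,j)=\max(i,j)-\varepsilon|i-j|=\tfrac12(i+j)+(\tfrac12-\varepsilon)|i-j|.$$
The function $g$ is subadditive.

Let $u^{[i]}$ be the shortest prefix of $u$ with $i$ ones, and let $u^{(i,i']}$ be what remains of $u^{[i']}$ after $u^{[i]}$ is removed. The *height* of a pair of words $u,v$ is
$$h(i,j)=\operatorname{LCS}(u^{[i]},v^{[j]}).$$
It is nondecreasing in each variable, and for $i\le i'$ and $j\le j'$ it satisfies
$$h(i',j')\ge h(i,j)+\operatorname{LCS}\bigl(u^{(i,i']},v^{(j,j']}\bigr).\tag{2}$$
In particular, $h(i+1,j+1)\ge h(i,j)+1$ and $h(i,j)\ge\min(i,j)$.

Our aim is to find prefixes on which the LCS exceeds $g$ by a linear amount.

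### 4.1 A dichotomy

We first show that, along a long stretch of small oscillation, a height that fails to exceed $g$ is hardly better than $\min(i,j)$.

**Lemma 11.** *For every $\xi>0$ there is an integer $L\ge1$ with the following property. Let $u,v$ be $8$-thick, and let $i_0\ge0$ and $D\ge1$ be integers. Suppose that $u^{(i_0,i_0+LD]}$ and $v^{(i_0,i_0+LD]}$ have oscillation at most $D/L$, and that*
$$h(i,j)\le g(i,j)+D/L\qquad\text{for all }i,j\in[i_0,i_0+LD].$$
*Then $h(i_0,i_0+D)$ and $h(i_0+D,i_0)$ are both at most $i_0+\xi D$.**Proof.* Suppose there are counterexamples with $L\to\infty$. Then $D\ge L$ tends to infinity as well. Consider the functions
$$(x,y)\mapsto\frac{h(i_0+\lfloor xD\rfloor,\,i_0+\lfloor yD\rfloor)-i_0}{D}.$$
By the bound on the oscillation, they are $2$-Lipschitz in each variable up to an error $o(1)$. Along a subsequence they converge locally uniformly to a Lipschitz function $H$ on $[0,\infty)^2$. This function is nondecreasing in each variable, and $\min(x,y)\le H(x,y)\le g(x,y)$.

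For each real $d$, the quantity $H(x,x+d)-x$ is bounded and nondecreasing in $x$. Let $\varphi(d)$ be its limit as $x\to\infty$. The convergence is locally uniform in $d$, and
$$\min(0,d)\le\varphi(d)\le\max(0,d)-\varepsilon|d|.\tag{3}$$
The monotonicity of $H$ gives $0\le\varphi(d+e)-\varphi(d)\le e$ for $e\ge0$.

**Claim.** *Wherever $\varphi'$ exists, it equals $0$ or $1$. There are no $d_1<d_2<d_3$ with $\varphi'(d_1)=\varphi'(d_3)\ne\varphi'(d_2)$.*

*Proof.* Let $d_1<d_2<d_3$ be any points of differentiability, with derivatives $\lambda_1,\lambda_2,\lambda_3$, and let $\nu>0$ be small. Choose $\rho>0$ so small that the integers $a_k=\lfloor d_k/\rho\rfloor$ are distinct, and so that $\varphi$ is within $\nu\rho$ of its tangent line at $d_k$ on $[d_k-3\rho,d_k+3\rho]$ for each $k$.

In a counterexample far along our subsequence, put $r=\lfloor\rho D\rfloor$ and define the blocks
$$X_p=u^{(i_0+pr,\;i_0+(p+1)r]},\qquad Y_p=v^{(i_0+pr,\;i_0+(p+1)r]}.$$
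Let $p$ run through a fixed finite range, as long as we like. We start this range late enough that $H(x,x+d)-x$ is within $\nu\rho$ of $\varphi(d)$ for all relevant $x$ and $d$.

For the indices $(i,j)$ that belong to the pair of blocks $X_p,Y_{p+a_k}$, we then have
$$h(i,j)=\text{const}+(1-\lambda_k)i+\lambda_kj+O(\nu r).$$
By (2), this pair satisfies the hypotheses of Corollary 9 with $\lambda=\lambda_k$ and $\eta=O(\nu)$. As $\nu$ is arbitrary, $\lambda_k\in\{0,1\}$. Moreover,
$$\operatorname{sc}X_p<\operatorname{sc}Y_{p+a_k}\ \text{ if }\lambda_k=0,\qquad\operatorname{sc}X_p>\operatorname{sc}Y_{p+a_k}\ \text{ if }\lambda_k=1 .$$

Suppose that $(\lambda_1,\lambda_2,\lambda_3)=(0,1,0)$. Then $\operatorname{sc}Y_{p+a_2}$ is smaller than both $\operatorname{sc}Y_{p+a_1}$ and $\operatorname{sc}Y_{p+a_3}$, for every $p$ in our range. So the sequence $\operatorname{sc}Y_p$ strictly decreases under a shift by $a_2-a_1$, and strictly increases under a shift by $a_3-a_2$. A shift by $(a_2-a_1)(a_3-a_2)$ gives a contradiction. The pattern $(1,0,1)$ is treated by reversing all the inequalities. ∎

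By (3), we have $\varphi(0)=0$. The upper bound in (3) then shows that there are points with $\varphi'=0$ arbitrarily close to $0$ on the right, and points with $\varphi'=1$ arbitrarily close to $0$ on the left. The claim now forces $\varphi'=0$ almost everywhere on $(0,\infty)$, and $\varphi'=1$ almost everywhere on $(-\infty,0)$.

Hence $\varphi(d)=\min(0,d)$, and so $H(x,y)\le x+\varphi(y-x)=\min(x,y)$. But our counterexamples give $H(0,1)\ge\xi$ or $H(1,0)\ge\xi$. ∎

### 4.2 A single step

The next lemma is the main step of the proof. It assumes no similarity between the two words. The bias term in it will telescope when the lemma is iterated.

**Lemma 12.** *There are $c,\kappa\in(0,1/100)$ and integers $K$ and $t\ge8$, depending only on $\varepsilon$, with the following property. Let $s\ge t$, and let $u,v$ be $t$-thick words of length at least $Ks$ and oscillation at most $s$. Then there are prefixes $U$ of $u$ and $V$ of $v$, each of length at most $Ks$ and not both empty, such that*
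$$\operatorname{LCS}(U,V)+\kappa(\operatorname{bias}U+\operatorname{bias}V)\ge g(\|U\|,\|V\|)+c(|U|+|V|).\tag{4}$$

*Proof.* We choose constants in the following order. Put
$$\theta=\min\Bigl\{\theta_0,\frac{\varepsilon}{4C_0},\frac1{100}\Bigr\},\qquad A=\Bigl\lceil\frac{4C_0+12}\varepsilon\Bigr\rceil .$$
Let $L$ be given by Lemma 11 for $\xi=\theta/(32A)$, and put $M=\lceil20AL^2/\theta\rceil$. Choose $\eta\le\min\{\theta/100,\,1/(7M)\}$ with $1/\eta$ an integer. Finally, put
$$\kappa=\frac\eta{28M},\qquad c=\frac{\kappa\eta}{14M},\qquad t=4\lceil1/\theta\rceil,\qquad K=\frac{9M}\eta .$$

**Choosing the scale.** The *position* of a subword of $u$ or $v$ is the number of ones that precede it in its word. A *bump* is a subword $X$ of $u$ or $v$ such that
$$|X|=w/\eta\quad\text{and}\quad\sigma_w(X)\ge\theta|X|\qquad\text{for some integer }w\ge1/\theta .$$
Every bump has $w<s$. By part 4 of Lemma 4, the prefix of $u$ of length $\lceil1/\theta\rceil/\eta$ is a bump.

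Choose a bump whose length $B$ and position $p$ maximize $B-p/M$. Then $p\le MB$. From now on $w=\eta B$ is fixed. Put $P=p+\theta MB\le2MB$.

**Claim 1.** *Every subword of length at most $B$ and position less than $P$ has defect at most $3\theta B$. Every prefix with fewer than $P$ ones has length at most $7MB$.*

*Proof.* Let $X$ have length $B$ and position less than $P$, and suppose that it starts among the first $7MB$ letters. Put $w'=\lceil(1+\theta)w\rceil\le(1+2\theta)w$. Extend $X$ to the right to length $w'/\eta\ge(1+\theta)B$, which is possible since both words have length at least $9MB$.

By the choice of $B$ and $p$, the extension is not a bump. Hence $\sigma_{w'}(X)\le\theta(1+2\theta)B$. Part 3 of Lemma 4 gives $\sigma_w(X)\le3\theta B$.

By part 2 of Lemma 4, such an $X$ has at least $B/3$ ones. So the first $7MB$ letters of each word contain at least $P$ ones, and both assertions follow. ∎

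Suppose, for a contradiction, that (4) always fails. By the choice of $c$ and $\kappa$, any prefixes $U,V$ with fewer than $P$ ones each then satisfy
$$\operatorname{LCS}(U,V)\le g(\|U\|,\|V\|)+\eta B.\tag{5}$$
Since $h(i,i)\ge i=g(i,i)$, the failure of (4) also gives
$$\operatorname{bias}u^{[i]}+\operatorname{bias}v^{[i]}\le\eta B\qquad\text{for }i<P.\tag{6}$$
Put $D=4AB$ and $i_1=p+B+1+2L^2D$. Note that $i_1+(A+5)B<P$.

**Claim 2.** *For every $i\le i_1$, we have $\sigma(u^{[i]})+\sigma(v^{[i]})\le3AB$.*

*Proof.* Since $\sigma=2Z+\operatorname{bias}$, by (6) it suffices to prove that $Z(u^{[i]})+Z(v^{[i]})\le AB$. Let $i\le i_1$ be the least index at which this fails.

Passing from $i-1$ to $i$ appends at most $B$ letters to each prefix, so the sum is at most $(A+2)B$. Therefore
$$T=\max\{\tau(u^{[i]}),\tau(v^{[i]})\}\le i+(A+3)B .$$
Let $U$ and $V$ be the shortest prefixes of $u$ and $v$ with $\tau\ge T$. They extend $u^{[i]}$ and $v^{[i]}$, they have $\tau<T+1$, and they have fewer than $P$ ones each. The number $S=Z(U)+Z(V)$ is at least $AB-w$.

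By Claim 1 and the inequality $7M\eta\le1$, Proposition 10 applies. It gives
$$\operatorname{LCS}(U,V)\ge T-\varepsilon S/4-C_0B .$$
On the other hand, $\|U\|$ and $\|V\|$ are within $1$ of $T-Z(U)$ and $T-Z(V)$ respectively. Since $Z\ge-w/2$, it follows that
$$g(\|U\|,\|V\|)\le T-\varepsilon S/2+w+2 .$$
By the choice of $A$, the LCS exceeds $g$ by at least $B$. This contradicts (5). ∎

**Applying the dichotomy.** Divide $(p+B+1,\,i_1]$ into $2L$ intervals of length $LD$. By Claim 2 and superadditivity, there is one of them, say $(i_0,i_0+LD]$, on which both words have defect at most $D/(2L)$. Both words then have oscillation at most $D/L$ there. In view of (5), Lemma 11 yields
$$h(i_0,i_0+D)\le i_0+\theta B/8\qquad\text{and}\qquad h(i_0+D,i_0)\le i_0+\theta B/8.\tag{7}$$

**Using the bump.** Our bump lies inside $u^{[i_0]}$ or $v^{[i_0]}$, so the defects of these two prefixes add up to at least $\theta B$. By (6),
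$$Z(u^{[i_0]})+Z(v^{[i_0]})\ge(\theta-\eta)B/2 .$$
The statements (6), (7) and Claim 2 are symmetric in $u$ and $v$, so we may assume that the first summand is the larger. By Lemma 6, a forward carrier along $u^{[i_0]}$ then has at least $e=\lceil\theta B/6\rceil$ stalled zeros.

Group these zeros, starting a new group whenever the load has reached $w$ since the previous stalled zero. To the first group assign the subword from its first member to its last. To each later group assign the subword that begins when the load is last equal to $w$ before the group, and ends with the last member of the group.

These subwords are disjoint and contain no stalled ones. In the first, the excess of zeros over ones equals the size of the group. In each later one, it equals the size of the group plus $w$. By keeping an initial run of these subwords and shortening the last one kept, we obtain $k\le e/w+2$ disjoint subwords of $u^{[i_0]}$ with total excess exactly $e$.

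Let $Q$ be the subsequence of $u^{[i_0]}$ formed by the zeros inside these subwords and the ones outside them. Its length is $i_0+e$.

Embed $Q$ greedily into $v^{[i_0+D]}$, and suppose that this prefix runs out before $Q$ is finished. Let $Y_1,Y_2,\dots$ be the subwords of $v$ read while we look for the zeros of the first, second, … chosen subword. Every zero inside the $Y_l$ is matched, and so is every one outside them. Counting the ones of $v^{[i_0+D]}$, and using Lemma 4 and Claim 2, we get
$$i_0+D\le|Q|+\sum_l\operatorname{bias}Y_l\le i_0+e+3AB+kw<i_0+4AB .$$
This is false, so the embedding succeeds. Hence $h(i_0,i_0+D)\ge i_0+e$, which contradicts (7). ∎

### 4.3 Iterating the step

If the LCS of two balanced words is close to $n/2$, then the gain from Lemma 12 can only be absorbed by the term $\varepsilon|i-j|$. So the steps must use up one word faster than the other.

**Proposition 13.** *Let $c,K,t$ be as in Lemma 12, and let $\delta>0$ be sufficiently small in terms of $\varepsilon$. Let $n$ be large, and put $D=\lfloor cn/16\rfloor$. Suppose that $u,v$ are $t$-thick words of length $n$ and oscillation at most $\delta n$, and that $\operatorname{LCS}(u,v)\le(1/2+\delta)n$.*

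*Then, possibly after exchanging $u$ and $v$,*
$$\operatorname{LCS}(U,V)\ge\|V\|-3\varepsilon D\tag{8}$$
*for all prefixes $U$ of $u$ and $V$ of $v$ that have at least $n/5$ ones each and satisfy $\bigl|\|U\|-\|V\|\bigr|\le2D$.*

*Proof.* Put $s=\delta n$. We take $\delta$ so small that $(K+2)s\le\varepsilon D$.

Apply Lemma 12, remove the two prefixes that it provides, and repeat. Stop as soon as at least $n/4$ letters have been removed in total. Suppose that the first $k$ rounds remove the prefixes $U^k$ and $V^k$, which have $i_k$ and $j_k$ ones. Summing (4), and using the subadditivity of $g$, gives
$$\operatorname{LCS}(U^k,V^k)\ge g(i_k,j_k)+c(|U^k|+|V^k|)-2s.\tag{9}$$
Note that $i_k,j_k<n/5$ for every $k$.

After the last round, match the remaining ones. This shows that
$$\operatorname{LCS}(u,v)\ge n/2-\varepsilon|i_k-j_k|+cn/4-3s$$
for the last $k$. Hence $|i_k-j_k|\ge cn/8\ge2D$. Exchanging the words if necessary, assume that $j_k-i_k\ge2D$.

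Now let $U,V$ be as in the statement, and put $d=\|V\|-\|U\|$. If $d\le0$, then matching ones proves (8). Otherwise, take the first $k$ with $j_k-i_k\ge d$, so that $j_k-i_k\le2D+Ks$. Use (9), and then match the remaining $\|V\|-j_k$ ones of $V$ to the remaining ones of $U$. We obtain
$$\operatorname{LCS}(U,V)\ge\|V\|-\varepsilon(2D+Ks)-2s\ge\|V\|-3\varepsilon D.\qquad∎$$

## 5 Proof of Theorems 1 and 2

*Proof of Theorem 2.* Choose $\varepsilon<1/(7C_1R)$, and let $c,t,\delta$ be as in Proposition 13.

Repeat every letter of every word $t$ times. This multiplies lengths and oscillations by $t$. It multiplies the LCS by at most $t$, because every $t$-th letter of a common subsequence of the new words gives a common subsequence of the old ones. So we may work with $t$-thick words, and we again write $n$ for their length.

Put $D=\lfloor cn/16\rfloor$ and $i_0=\lfloor n/4\rfloor$, and recall that $2\delta n\le\varepsilon D$. Define
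$$m(u)=\operatorname{sc}u^{(i_0,i_0+D]}.$$

Suppose that $\operatorname{LCS}(u,v)\le(1/2+\delta)n$, and name the two words so that (8) holds. Now apply Proposition 13 to the reversed words. It gives one of the following two bounds, valid for all suffixes $U$ of $u$ and $V$ of $v$ that satisfy the same conditions on their numbers of ones:
$$\operatorname{LCS}(U,V)\ge\|U\|-3\varepsilon D,\qquad\text{or}\qquad\operatorname{LCS}(U,V)\ge\|V\|-3\varepsilon D .$$
The first alternative is impossible. Indeed, cutting $u$ after $u^{[i_0]}$ and $v$ after $v^{[i_0+D]}$ would give
$$\operatorname{LCS}(u,v)\ge\|u\|+D-6\varepsilon D>(1/2+\delta)n .$$
So the second alternative holds.

Let $X=u^{(i_0,i_0+D]}$ and $Y=v^{(i_0,i_0+D]}$, and let $X'$ and $Y'$ be subwords of $X$ and $Y$. Apply (8) to the prefixes that precede $X'$ and $Y'$, and the second alternative to the suffixes that follow them. This gives
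$$(1/2+\delta)n\ge\operatorname{LCS}(X',Y')+\|v\|-\|Y'\|-6\varepsilon D .$$
Hence $\operatorname{LCS}(X',Y')\le\|Y'\|+7\varepsilon D$.

Corollary 9 now applies with $r=D$, $\lambda=1$ and $\eta=7\varepsilon$. Since $\lambda>C_1\eta$, we are in its second case. Therefore $m(v)\le7C_1\varepsilon\,m(u)\le m(u)/R$. ∎

*Proof of Theorem 1. Part 1:* Put $R=\lceil2/\delta\rceil$. For each power $a\le n$ of $R$, take the first $n$ letters of the periodic word with period $1^a2^a\cdots q^a$.

Consider a common subsequence of the words with parameters $a<b$. It has at most $n/b+1\le2n/b$ runs. A run of length $\ell$ spans at least $q(\ell-a)$ letters of the first word. So the subsequence has length at most $n/q+2an/b\le(1/q+\delta)n$.

*Part 2, for $q=2$:* Let $\delta$ and $t$ be given by Theorem 2, and let $n$ be large. Consider a set of words in which every pair has $\operatorname{LCS}\le(1/2+\delta/4)n$. By Theorem 2, at most $1+\log_R(tn)$ of them have oscillation at most $\delta n$. It remains to show that the number of other words is bounded.

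Put $M=\lceil100/\delta\rceil$. For each word, record the biases of its prefixes of lengths $\lfloor kn/M\rfloor$ for $0\le k\le M$, rounded down to multiples of $n/M$. There are at most $(2M+1)^{M+1}$ possible records. If $u$ and $v$ have the same record, then the biases of any two of their prefixes of equal length differ by at most $3n/M+2$.

Suppose also that $u$ has a subword of absolute bias greater than $\delta n$. Cut both words at the two ends of this subword. In each of the three parts, match the letter that is in the majority in $u$. This gives
$$\operatorname{LCS}(u,v)\ge n/2+\delta n/2-9n/M-6>(1/2+\delta/4)n .$$
So each record is held by at most one word of oscillation greater than $\delta n$. This proves part 2 with $\delta/4$ in place of $\delta$. Small values of $n$ are absorbed into $C$.

*Part 2, for general $q$:* Sort the words according to their two most frequent letters. In each word, keep only the first $n'=\lceil2n/q\rceil$ occurrences of these two letters. Within each class we obtain binary words with pairwise $\operatorname{LCS}\le(1/2+q\delta/2)n'$, and these words are distinct if $q\delta<1$. Hence
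$$N_q(n,\delta)\le q^2N_2(n',q\delta/2).$$
Now apply the binary case with $R^{q^2}$ in place of $R$. ∎

## 6 Remarks

- Lemma 11 is proved by compactness, so we obtain no numerical value for $\delta$ in Theorem 1. By [2], the conclusion $N_2(n,\delta)=\Theta(\log n)$ fails for $\delta>3/2-\sqrt2$. We do not know whether it holds for every fixed $\delta$ below that value.

- Theorem 1 shows that $\limsup_n N_2(n,\delta)/\log n$ tends to $0$ as $\delta\to0$, and that it is at least of order $1/\log(1/\delta)$. The lower bound would be of the right order if Theorem 2 held with $R$ equal to a negative power of $\delta$. The loss in Corollary 9 is only linear, so the obstacle lies in Section 4.

- Theorem 2 has no converse, since $m(u)$ depends on only one block of $u$. It would be interesting to characterize the pairs of balanced words with $\operatorname{LCS}=(1/2+o(1))n$.
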